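\documentclass[11pt,oneside]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb}
\newcommand\dd{\mathrm{d}}
\newcommand\e{\mathrm{e}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbf{E}}
\newcommand\M{\mathcal{M}}
\newcommand\N{\mathcal{N}}
\newcommand\G{\mathcal{G}}
\newcommand\m{\mathfrak{m}}
\newcommand\x{\mathbf{x}}
\newcommand\cc{\mathbf{c}}
\newcommand\Sh{\mathsf{S}}
\newcommand\lec{\preccurlyeq}
\renewcommand\Re{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Ambient prime geodesic theorems beyond the exponent $5/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count primitive closed geodesics with length and holonomy in prescribed intervals on an arbitrary compact oriented hyperbolic 3-manifold, and we lower the exponent in the error term from $5/3$ to $18/11+\epsilon$. No arithmeticity is assumed. The main input is a fourth moment estimate of square-root strength for sums over the lattice, proved by induction on scales.
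\end{abstract}

\maketitle

\section{Introduction}

A closed geodesic on an oriented hyperbolic 3-manifold has a length and a holonomy, the angle by which parallel transport turns its normal plane. The trace formula counts geodesics very accurately when these invariants are sampled smoothly. Sharp cutoffs bring in a long spectral sum, which for a general manifold is customarily estimated term by term. In this paper we find cancellation by working with the lattice directly.

\subsection{Counting by length and holonomy}
Throughout, $\Gamma$ is a fixed uniform torsion-free lattice in $G=\mathrm{PSL}_2\C$. Every $\gamma\neq1$ in $\Gamma$ is conjugate to $\mathrm{diag}(e^{(\ell+i\theta)/2},e^{-(\ell+i\theta)/2})$, where $\ell=\ell(\gamma)>0$ is its length and $\theta=\mathrm{hol}(\gamma)\in\R/2\pi\Z$ its holonomy. Let $\pi_\Gamma(I,J)$ be the number of primitive conjugacy classes with $(\ell,\theta)\in I\times J$, and put
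\[
E_\Gamma(I,J)=\pi_\Gamma(I,J)-\iint_{I\times J}\dd\varpi_\Gamma(t)\,\frac{\dd\theta}{2\pi},\qquad
\dd\varpi_\Gamma(t)=\Big(e^{2t}+\sum_j e^{(1+\nu_j)t}\Big)\frac{\dd t}{t}.
\]
Here $1-\nu_j^2$, with $\nu_j>0$, are the Laplace eigenvalues of $\Gamma\backslash\mathbb{H}^3$ in $(0,1)$.

For the full circle $J$ and $I=[2,x]$, Sarnak \cite{Sa} obtained the error term $\mathrm{O}(e^{(5/3+\epsilon)x})$. Holonomy was shown to equidistribute by Sarnak and Wakayama \cite{SW}, and Margulis, Mohammadi and Oh \cite{MMO} gave a power saving for a wide class of groups. The closest precursor of this paper is the theorem of Dever and Mili\'cevi\'c \cite[Theorem 1.1]{DM}: for all intervals $I\subseteq[2,x]$ and $J\subseteq\R/2\pi\Z$,
\begin{equation}\label{DM}
E_\Gamma(I,J)\ll_\Gamma(|I|+|J|)^{2/3}\frac{e^{5x/3}}{x^{2/3}}+\frac{e^{3x/2}}{x^{1/2}}.
\end{equation}
Arithmetic methods give smaller exponents in the length aspect for Bianchi groups; see \cite{BCCFL,BBCL,Ka,LQ}. For general $\Gamma$, we know of no established exponent below $5/3$ in the literature, even for lengths alone.\footnote{The exponent $3/2$ is stated for lengths in the preprint \cite{Av}. In \S3 there, the cost of smoothing the main term $N^2/2$ over a range $H$ of norms is taken to be $\mathrm{O}(H^2)$. It has order $NH$, and with this correction the argument gives $5/3$.} Our main result is as follows.

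\begin{theorem}\label{main}
Let $\Gamma$ be any uniform torsion-free lattice in $\mathrm{PSL}_2\C$, and let $\epsilon>0$. For all intervals $I\subseteq[2,x]$ and $J\subseteq\R/2\pi\Z$,
\[
\pi_\Gamma(I,J)=\iint_{I\times J}\dd\varpi_\Gamma(t)\,\frac{\dd\theta}{2\pi}
+\mathrm{O}_{\Gamma,\epsilon}\Big((|I|+|J|)^{3/11}e^{(18/11+\epsilon)x}+e^{3x/2}\Big).
\]
\end{theorem}

In particular, the prime geodesic theorem and the equidistribution of holonomy hold with error $\mathrm{O}(e^{(18/11+\epsilon)x})$, uniformly in $J$. For lengths near $x$, if one of $I$, $J$ has size $\asymp1$, the other may shrink to $e^{-(4/11-\epsilon)x}$, where \eqref{DM} allows $e^{-(1/3-\epsilon)x}$.

Theorem \ref{main} saves a power over \eqref{DM} whenever $|I|+|J|\geqslant e^{-(1/13-\epsilon)x}$. It gives nothing new if $|I|+|J|\leqslant e^{-x/13}$. The best uniform exponent one could hope for is $3/2$ (see Remark \ref{lower}), and we do not reach it.

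\subsection{Fourth moments and geodesic sums}
Write $X=e^x$. The trace formula bounds the contribution of frequencies of size $T$ to $E_\Gamma(I,J)$ by about $XT^2$. Proposition \ref{geod} replaces this with $X^{3/2+\epsilon}T^{3/8}$. Balancing the new bound against the smoothing error $X^2/T$ gives $T=X^{4/11}$ and the exponent $18/11$.

The saving comes from the translates $g_1^{-1}\Gamma g_2$, with $g_1,g_2\in\Gamma\backslash G$ random. Take a box containing about $B$ elements of such a translate, and count them, with an oscillating weight, in a slab of thickness $1/T$. Theorem \ref{fourth} shows that for $B=T^{3/2}$ the fourth moment of this count is $\mathrm{O}(T^\epsilon(B/T)^2)$. Its proof uses only that the random set has bounded density and a law invariant under $G\times G$.

\subsection{Overview}
In Section \ref{s2} we attach to quadruples of lattice points an oscillatory sum $\M$ and a positive count $\N$. In Section \ref{s3} we bound each in terms of the other and study how they change with the scale. In Section \ref{s4} we sort quadruples by the degeneracy of a Hessian. Degenerate ones are rare, and for them we reduce $B$; for the others we can afford to reduce $T$. The two bounds together improve any estimate for $\M$ that is weaker than the desired one. Section \ref{s5} passes to conjugacy classes, and Section \ref{s6} to sharp cutoffs.

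Several ideas are adapted from elsewhere. A self-improving passage between a fourth moment and a count of near-solutions was used by Robert and Sargos \cite{RS}. The treatment of degenerate quadruples is modelled on the broad--narrow method of Bourgain and Guth \cite{BG}, and Lemma \ref{highlow} on the high--low method of Guth, Solomon and Wang \cite{GSW}. The final smoothing, and the estimate for low frequencies, come from \cite{DM}.

\subsection{Notation}\label{notation}
The parameter $X$ is large, $\e(t)=e^{2\pi it}$, and implied constants may depend on $\Gamma$. We write $f\lec g$ if $f\ll_\epsilon X^\epsilon g$ for every $\epsilon>0$. A quantity is \emph{negligible} if it is $\mathrm{O}_N(X^{-N})$ for every $N$.

A \emph{bounded family} is a set of smooth functions with supports in one compact set and with each derivative uniformly bounded. By Fourier series, the members $w$ of a bounded family on a product space can be written as
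\begin{equation}\label{sep}
w=\sum_n c_n(w)\prod_j w_{n,j},\qquad \sum_n\sup_w|c_n(w)|<\infty,
\end{equation}
where the $w_{n,j}$ do not depend on $w$ and form a bounded family on the $j$th factor.

\section{Random translates of the lattice}\label{s2}

In this section we set up the two quantities on which the induction runs, and we prove the geometric estimate that it needs.

\subsection{Coordinates and symmetries}
Let $\mathbf n(z)$ and $\bar{\mathbf n}(z)$ be the upper and lower unipotent matrices with entry $z$, and let $\mathbf a(\tau)=\mathrm{diag}(\tau,\tau^{-1})$. For $p=(p',p'')\in\C^2$ put
\[
b(p,\tau)=\bar{\mathbf n}(p')\mathbf a(\tau)\mathbf n(p'')=\tau\begin{pmatrix}1&p''\\p'&p'p''+\tau^{-2}\end{pmatrix}.
\]
For $B\geqslant1$ define
\[
\Lambda_B=\Lambda_B(g_1,g_2)=\big\{(p,L)\in\C^2\times\C:\ b(p,B^{1/4}e^L)\in g_1^{-1}\Gamma g_2\big\}.
\]
We regard $\Lambda_B$ as a random set, and $\E$ denotes the average over $(g_1,g_2)\in(\Gamma\backslash G)^2$. For bounded $(p,L)$ and small $z=(z',z'')\in\C^2$, let $\Sh_z(p,L)=(\partial_zL(z),L(z))$, where
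\begin{equation}\label{flow}
L(z)=L+\log\big((1+p'z')(1+p''z'')+z'z''B^{-1/2}e^{-2L}\big).
\end{equation}

\begin{lemma}\label{sym}
\textup{(a)} For $c\in\C^2$ and $\rho\geqslant B^{-1/4}$, the image of $\Lambda_B$ under $(p,L)\mapsto((p-c)/\rho,L)$ has the law of $\Lambda_{\rho^4B}$.

\textup{(b)} The set $\Lambda_B$ always has $\mathrm{O}_C(B)$ points with $|p|,|L|\leqslant C$.

\textup{(c)} The maps $\Sh_z$ form a local action of $\C^2$ which, where defined, preserves the law of $\Lambda_B$.
\end{lemma}

\begin{proof}
The law of $g_1^{-1}\Gamma g_2$ is invariant under left and right multiplication. Thus (a) follows from
\[
\mathbf a(\sqrt\rho)\bar{\mathbf n}(-c')\,b(p,\tau)\,\mathbf n(-c'')\mathbf a(\sqrt\rho)=b((p-c)/\rho,\rho\tau),
\]
and (c) holds because $\Sh_z$ is the map $b\mapsto\mathbf n(z')b\,\bar{\mathbf n}(z'')$ in coordinates. For $B=1$, (b) holds since $\Gamma$ is discrete and $g_1,g_2$ may be taken in a compact set. In general, cover $|p|\leqslant C$ by $\mathrm{O}(B)$ balls of radius $B^{-1/4}$ and use the displayed identity.
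\end{proof}

\subsection{Quadruples}
Fix $0<\delta\leqslant1/100$ and put $P=X^\delta$. Until the proof of Theorem \ref{fourth}, constants may depend on $\delta$. Let $\omega\in\C$ have modulus $1$, and write $F=\Re(\omega L)$. All estimates are uniform in $\omega$.

A \emph{configuration} is a tuple $\x=(p_i,L_i,\xi_i)_{i=1}^4$, where the $\xi_i$ are real and $\xi_1+\xi_2=\xi_3+\xi_4$. Its \emph{normalized coordinates} are $p_i$, $L_i$ and $P(\xi_i-1)$. Let $\mathcal D_C$ be the set where all of these have size at most $C$. Define a measure on configurations by
\[
\int f\,\dd\m_B=P^3B^{-4}\,\E\sum_{(p_i,L_i)_i\in\Lambda_B^4}\iiint f(\x)\,\dd\xi_1\,\dd\xi_2\,\dd\xi_3.
\]
Then $\m_B(\mathcal D_C)\ll_C1$. With the signs $\pm$ running through $+,+,-,-$, put
\[
\Phi(\x)=\sum_i\pm\xi_iF_i,\qquad A(\x)=\sum_i\pm\xi_ip_i.
\]
For parameters in $[1,X^2]$, we define
\begin{align}
\M(B,T)&=T^4\sup_a\Big|\iint a(\lambda,\x)\,\e(T\lambda\Phi(\x))\,\dd\lambda\,\dd\m_B(\x)\Big|,\label{Mdef}\\
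\N(B;V,W,Y)&=VW^4Y^2\,\m_B\Big\{\x\in\mathcal D_C:|\Phi|\leqslant\frac CV,\ |A|\leqslant\frac CW,\ \max_{i,j}|F_i-F_j|\leqslant\frac CY\Big\}.\label{Ndef}
\end{align}
Here $a$ runs through a bounded family of functions of $\lambda\in\R\setminus\{0\}$ and the normalized coordinates. We abbreviate $\N(B,T)=\N(B;T,\sqrt T,\sqrt T)$. Trivially,
\begin{equation}\label{triv}
\M(B,T)+\N(B,T)\ll T^4.
\end{equation}

We suppress the family and the constant $C$ from the notation. An inequality between such quantities means that for each choice on the left (and each $\epsilon$) there is a choice on the right for which it holds, uniformly in $X$, $\omega$ and the other parameters. The number of inequalities that we compose never depends on $X$.

For $d=(z,s,t)\in\C^2\times\R^2=\R^6$ with $|d|\ll1/P$, let $\Sh_d$ apply $\Sh_z$ to all four points and add $(s+t,0,s,t)$ to $(\xi_i)$. This local action preserves $\m_B$ and moves the normalized coordinates by $\mathrm{O}(1)$. We write $\nabla$ for differentiation along it. All such derivatives of $\Phi$, $A$ and $F_i$ are bounded on $\mathcal D_C$, and
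\begin{equation}\label{grad}
d\cdot\nabla\Phi=\Re(\omega A\cdot z)+s(F_1-F_3)+t(F_1-F_4),
\end{equation}
where $A\cdot z=A'z'+A''z''$. Also $\Phi=\sum\pm\xi_i(F_i-F_1)$. Hence, for $V\geqslant W=Y$, the conditions in \eqref{Ndef} are equivalent, up to constants, to
\begin{equation}\label{equiv}
\Phi\ll1/V,\qquad\nabla\Phi\ll1/W.
\end{equation}

\subsection{Cells and the Hessian}
Let $1/P\leqslant\rho\leqslant1$. A \emph{$\rho$-cell} is a tuple $\cc=(c_i)\in(\rho\Z[i]^2)^4$ of size $\mathrm{O}(1)$. A configuration \emph{lies over} $\cc$ if $|p_i-c_i|\leqslant C\rho$ for all $i$. Define $\N_\cc$ by adding this condition to \eqref{Ndef}. Define $\M_\cc$ as in \eqref{Mdef}, with $(p_i-c_i)/\rho$ replacing $p_i$ among the normalized coordinates. By a partition of unity and bounded overlap,
\[
\M\ll\sum_\cc\M_\cc,\qquad\N\ll\sum_\cc\N_\cc\ll\N.
\]

Call $\cc$ \emph{admissible} if $c_1+c_2-c_3-c_4\ll\rho$, with a sufficiently large constant. As $\xi_i=1+\mathrm{O}(\rho)$, only admissible cells contribute to $\N$ when $W\geqslant P$. Put $u=c_1-c_3$ and $v=c_1-c_4$. Each pair $(u,v)$ comes from $\mathrm{O}(\rho^{-4})$ admissible cells, so there are $\mathrm{O}(\rho^{-12})$ of these in all.

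Let $H=H(u,v)$ be the Hessian matrix of the quadratic form
\[
(z,s,t)\mapsto\Re\Big(\omega\big[(su+tv)\cdot z-u'v'z'^2-u''v''z''^2\big]\Big).
\]
Suppose that $\x\in\mathcal D_C$ lies over an admissible cell and $B\geqslant P^2$. Then $\sum\pm\xi_ip_i'^2=2u'v'+\mathrm{O}(\rho)$, and likewise in the second coordinate. So \eqref{flow} gives
\begin{equation}\label{hess}
\nabla^2\Phi(\x)=H+\mathrm{O}(\rho).
\end{equation}
Let $\sigma_1\geqslant\dots\geqslant\sigma_6$ be the singular values of $H$, and $\sigma'_1,\sigma'_2$ those of the real $2\times4$ matrix with rows $u,v$. We measure degeneracy by
\[
\G_\cc=\prod_{j=1}^6(\rho+\sigma_j)^{-1},\qquad\G'_\cc=\prod_{j=1}^2(\rho+\sigma'_j)^{-2}.
\]

\begin{lemma}\label{geom}
We have $1\ll\G_\cc\ll\rho^{-4}(|u|+|v|)^{-2}$. Summing over admissible cells,
\[
\sum_\cc\G_\cc\lec\rho^{-12},\qquad\sum_\cc\G'_\cc\ll\rho^{-12}.
\]
\end{lemma}

\begin{proof}
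The matrix $H$ is bounded. Its $(s,t)$-block vanishes, so it has a $2\times2$ minor of size $\gg(|u|+|v|)^2$. Thus $\sigma_1\sigma_2\gg(|u|+|v|)^2$, which gives the first claim.

Both weights change by a bounded factor when $(u,v)$ moves by $\mathrm{O}(\rho)$. Each sum is therefore $\mathrm{O}(\rho^{-12})$ times the integral of its weight over a bounded set of $(u,v)$. We have $\G'\leqslant|u|^{-2}|v^\perp|^{-2}$, where $v^\perp\in\R^3$ is the component of $v$ orthogonal to $u\in\R^4$. This is locally integrable. Also $\G\leqslant\rho^{-6\epsilon}|\det H|^{-1+\epsilon}$. It remains to show that $|\det H|^{-1+\epsilon}$ is locally integrable, uniformly in $\omega$, for small $\epsilon>0$.

Put $\zeta'=u'/v'$ and $\zeta''=u''/v''$. Completing the squares in $z'$ and $z''$ gives $|\det H|=4|u'v'u''v''|^2|\Delta|$, where
\[
\Delta=\Re\big(\omega(\zeta'+\zeta'')\big)\Re\big(\omega(1/\zeta'+1/\zeta'')\big)-4(\Re\omega)^2.
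\]
With respect to Haar measure on $(\C^\times)^4$, the integrand is a constant times $|u'v'u''v''|^{2\epsilon}|\Delta|^{-1+\epsilon}$. The first factor is summable over products of dyadic annuli, so it suffices to bound the Haar integral of $|\Delta|^{-1+\epsilon}$ uniformly on each such product. Write
\[
\zeta'=\mu\nu,\quad\zeta''=\mu/\nu,\quad\phi=\arg\mu,\quad\omega(\nu+1/\nu)=\alpha+i\beta,\quad2\omega=\alpha_0+i\beta_0.
\]
Then $\Delta=m\cos^2\phi-n\sin^2\phi$, with $m=\alpha^2-\alpha_0^2$ and $n=\beta^2+\alpha_0^2$. If $\sin^2\phi_0=|m|/(|m|+n)$, then
\[
|\Delta|\geqslant(|m|+n)|\sin(\phi-\phi_0)\sin(\phi+\phi_0)|\geqslant|mn|^{1/2}\min_\pm|\sin(\phi\pm\phi_0)|.
\]
After integrating over $\phi$, we are left with
\[
\iint|\alpha^2-\alpha_0^2|^{-(1-\epsilon)/2}(\beta^2+\alpha_0^2)^{-(1-\epsilon)/2}\frac{\dd\alpha\,\dd\beta}{|(\alpha+i\beta)^2-4\omega^2|},
\]
taken over the image of a region $\max(|\nu|,1/|\nu|)\asymp R$. On this image $\alpha,\beta\ll R$. At distance at least $1/2$ from $\pm2\omega$ the denominator is $\gg R^2$, and this part contributes $\mathrm{O}(R^{2\epsilon-2})$. Within distance $1/2$ of $\pm2\omega$ we have $\beta^2+\alpha_0^2\gg1$, and the denominator is $\gg|\alpha\mp\alpha_0|^{\epsilon/2}|\beta\mp\beta_0|^{1-\epsilon/2}$. The singularities in each variable then have total order $1-\epsilon/2$, so this part is $\mathrm{O}_\epsilon(1)$ by H\"older's inequality.
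\end{proof}

\section{Passage between scales}\label{s3}

In this section we prove the inequalities relating $\M$ and $\N$. Cells always have a size $\rho\in[1/P,1]$.

\subsection{Rescaling a cell}

\begin{lemma}\label{rescale}
For every $\rho$-cell $\cc$, provided that the parameters on the right are at least $1$,
\[
\M_\cc(B,T)\ll\rho^{16}\M(\rho^4B,T),\qquad\N_\cc(B;V,W,Y)\ll\rho^{12}\N(\rho^4B;V,\rho W,Y).
\]
The first bound remains valid if the amplitudes on the left are only measurable in $\lambda$, with the same bounds on their supports and on their other derivatives.
\end{lemma}

\begin{proof}
By \eqref{sep}, we may suppose that the amplitude is $w_0(\lambda)w_1w_2\overline{w_3w_4}$. Here $w_i$ depends only on $(p_i,L_i,\xi_i)$, and $|w_0|\leqslant\phi$ for a fixed $\phi\in C_c^\infty(\R\setminus\{0\})$. By Plancherel's theorem, the integral in \eqref{Mdef} equals
\[
P^3B^{-4}\,\E\iint w_0(\lambda)S_1S_2\overline{S_3S_4}\,\dd r\,\dd\lambda,\qquad S_i=\sum_{(p,L)\in\Lambda_B}\int w_i(p,L,\xi)\,\e\big(\xi(T\lambda F+r)\big)\,\dd\xi.
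\]
H\"older's inequality bounds this by the largest of $P^3B^{-4}\E\iint\phi|S_i|^4$. Each of these is an integral as in \eqref{Mdef}, with all four points near the single centre $c_i$. Lemma \ref{sym}(a) turns it into $\rho^{16}$ times an integral against $\m_{\rho^4B}$, which proves the first bound.

For the second, choose $k\in C_c^\infty(\R\times\R^4)$ with $k\geqslant0$, $\hat k\geqslant0$, and $k\geqslant1$ on a large ball. For $n\in\Z$, let $w_{i,n}$ be the indicator function of
\[
|p-c_i|\leqslant C\rho,\qquad|L|\leqslant C,\qquad|\xi-1|\leqslant C/P,\qquad|YF-n|\leqslant C+1.
\]
The measure defining $\N_\cc$ is at most
\[
\sum_n\int k(V\Phi,WA)\prod_iw_{i,n}(p_i,L_i,\xi_i)\,\dd\m_B=P^3B^{-4}\sum_n\E\iiint\hat k(\lambda,\zeta)S_1S_2\overline{S_3S_4}\,\dd r\,\dd\lambda\,\dd\zeta,
\]
where now $S_i=\sum_{\Lambda_B}\int w_{i,n}\,\e(\xi(\lambda VF+W\langle\zeta,p\rangle+r))\,\dd\xi$. Apply H\"older's inequality in all variables, including $n$, and undo the Fourier expansion. Up to a constant, we obtain the measure of a set as in \eqref{Ndef}, with a larger $C$ and with all four points within $C\rho$ of one $c_i$. Since $\sum\pm\xi_j=0$, the substitution $p\mapsto(p-c_i)/\rho$ replaces $A$ by $A/\rho$. Lemma \ref{sym}(a) supplies a factor $\rho^{16}$, and the normalization in \eqref{Ndef} a factor $\rho^{-4}$.
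\end{proof}

\subsection{Passage from oscillation to counting}

\begin{lemma}\label{forward}
For $T\geqslant P^6$, every cell $\cc$, and every fixed $0<\epsilon<\delta$,
\[
\M_\cc(B,T)\ll X^{4\epsilon}\N_\cc(B,TX^{-\epsilon})+X^{-100}.
\]
In particular, inadmissible cells contribute $\mathrm{O}(X^{-50})$ to $\M(B,T)$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R^6)$ have integral $1$. By invariance of $\m_B$, the integral to be estimated is $\int\mathcal J\,\dd\m_B$, where
\[
\mathcal J(\x)=\iint\chi(d)\,a(\lambda,\Sh_{d/\sqrt T}\x)\,\e\big(T\lambda\Phi(\Sh_{d/\sqrt T}\x)\big)\,\dd d\,\dd\lambda.
\]
The phase is $\lambda T\Phi(\x)+\lambda d\cdot\sqrt T\,\nabla\Phi(\x)$ plus a function of $(\lambda,d)$ with bounded derivatives. The amplitude also has bounded derivatives, because $\sqrt T\geqslant P\geqslant1/\rho$. Integration by parts in the variables $(\lambda,\lambda d)$ gives
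\[
\mathcal J\ll_N\big(1+T|\Phi|+\sqrt T|\nabla\Phi|\big)^{-N}.
\]
The support of $\mathcal J$ lies in some $\mathcal D_C$ and over $\cc$, so the claim follows from \eqref{equiv}.
\end{proof}

\subsection{Passage to coarser counts}

\begin{lemma}\label{coarse}
Let $B,W\geqslant P^2$ and $V\leqslant W^2$, and put $V'=\min(V,\rho^2W^2)$. For every admissible $\rho$-cell $\cc$,
\begin{align}
\N_\cc(B;V,W,W)&\ll(V/V')\,\G_\cc\,\N_\cc(B;V',\rho W,\rho W),\label{co1}\\
\N_\cc(B;V,W,W/\rho^2)&\ll\G'_\cc\,\N_\cc(B;V,W,W).\label{co2}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal E$ and $\mathcal E'$ be the sets measured on the left and on the right. If $\Sh_{-d}\mathcal E\subseteq\mathcal E'$ for all $d$ in a ball $\mathcal B$, then invariance of $\m_B$ and Fubini's theorem give
\begin{equation}\label{avg}
\m_B(\mathcal E)\leqslant\m_B(\mathcal E')\sup_{\x\in\mathcal E'}\frac{|\{d\in\mathcal B:\Sh_d\x\in\mathcal E\}|}{|\mathcal B|}.
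\end{equation}

For \eqref{co1}, take the ball $|d|\leqslant1/(\rho W)$ in $\R^6$. Starting in $\mathcal E$, such a shift changes $A$ and the $F_i$ by $\mathrm{O}(1/(\rho W))$. By \eqref{grad}, it changes $\Phi$ by $\mathrm{O}((\rho W)^{-2})$. As $|d|\leqslant1/P$, the required inclusion holds after enlarging $C$. If $\x\in\mathcal E'$ and $\Sh_d\x\in\mathcal E$, then \eqref{hess} shows that
\[
|\nabla\Phi(\x)+Hd|\ll1/W+\rho|d|+|d|^2\ll1/W.
\]
Thus the ratio in \eqref{avg} is $\ll\prod_j\min(1,\rho/\sigma_j)\ll\rho^6\G_\cc$, which gives \eqref{co1}.

For \eqref{co2}, take $s=t=0$ and the ball $|z|\leqslant1/W$ in $\C^2$. The inclusion holds in the same way. The functions $F_1-F_3$ and $F_1-F_4$ are affine in $z$ up to an error $\mathrm{O}(W^{-2})=\mathrm{O}(\rho^2/W)$. Their linear part has singular values $\sigma'_j+\mathrm{O}(\rho)$. The $j$th singular direction contributes to the ratio in \eqref{avg} a factor $\mathrm{O}(1)$ if $\sigma_j'\ll\rho$, and $\mathrm{O}(\rho^2/\sigma_j')$ otherwise. In both cases the factor is $\ll\rho^2(\rho+\sigma_j')^{-2}$. So the ratio is $\ll\rho^4\G'_\cc$, which gives \eqref{co2}.
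\end{proof}

The weights $\G_\cc$ and $\G'_\cc$ are essentially bounded on average. We can therefore coarsen the full count at no loss, provided that we also reduce $B$.

\begin{lemma}\label{free}
If $\rho\geqslant P^{-1/6}$, $B\geqslant P^6$, $W\geqslant P^3$ and $V\leqslant\rho^6W^2$, then
\[
\N(B;V,W,W)\lec\N(\rho^8B;V,\rho^3W,\rho^3W).
\]
\end{lemma}

\begin{proof}
Put $B_*=\rho^8B$, $W_*=\rho^3W$, $\rho_j=\rho^{2^{-j}}$, and
\[
\N^{(j)}=\N(B_*/\rho_j^4;V,W_*/\rho_j,W_*/\rho_j^2).
\]
Split the left side into $\rho$-cells, apply \eqref{co1} and then Lemma \ref{rescale}, and sum using Lemma \ref{geom}. This gives $\N(B;V,W,W)\lec\N^{(0)}$. The same steps with $\rho_{j+1}$-cells and \eqref{co2} give $\N^{(j)}\ll\N^{(j+1)}$. Finally, Lemma \ref{rescale} for $\rho_j$-cells gives
\[
\N^{(j)}\ll\N(B_*;V,W_*,W_*/\rho_j^2)\leqslant\rho_j^{-4}\N(B_*;V,W_*,W_*).
\]
Take $j$ large in terms of $\epsilon$.
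\end{proof}

\subsection{Passage from counting to oscillation}

\begin{lemma}\label{highlow}
Let $B,T\geqslant P^6$, $1\leqslant Q\leqslant P$ and $W=\sqrt T$. Then
\[
\N(B,T)\lec\N(B;T/Q,W,W)+Q^3\sup_{T/Q\leqslant T'\leqslant T}\M(B/Q^4,T')+1.
\]
\end{lemma}

\begin{proof}
Since $\N(B,T)\leqslant Q\,\N(B;T/Q,W,W)$, we may assume that $Q>X^\epsilon$. By \eqref{equiv},
\[
\N(B,T)\leqslant T^4\int a_0(\x)\,\chi(W\nabla\Phi)\int\phi(\lambda)\,\e(T\lambda\Phi)\,\dd\lambda\,\dd\m_B.
\]
Here $a_0$ is a non-negative smooth cutoff in the normalized coordinates, $\chi$ is a non-negative smooth cutoff on $\R^6$, and $\phi\in C_c^\infty((-\frac12,\frac12))$ has a non-negative Fourier transform which is at least $1$ on $[-C,C]$.

Split $\phi$ smoothly into a piece supported on $|\lambda|\ll X^\epsilon/Q$ and $\mathrm{O}(\log X)$ dyadic pieces $|\lambda|\asymp T'/T$, with $T/Q\leqslant T'\leqslant T$. For the first piece, the inner integral is $\mathrm{O}(X^\epsilon/Q)$, and it is negligible unless $|\Phi|\leqslant Q/T$. By \eqref{equiv}, this piece contributes $\ll X^\epsilon\N(B;T/Q,W,W)+1$.

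For a dyadic piece, rescale $\lambda$ and apply Fourier inversion to $\chi$. Its contribution becomes
\[
T^3T'\int\hat\chi(\zeta)\iint\phi_1(\lambda)\,a_0(\x)\,\e\big(T'\lambda(\Phi+d\cdot\nabla\Phi)(\x)\big)\,\dd\m_B\,\dd\lambda\,\dd\zeta,\qquad d=\frac{W\zeta}{T'\lambda},
\]
where $\phi_1$ is bounded and supported on $|\lambda|\asymp1$. The range $|\zeta|>P$ is negligible. In the remaining range, $|d|\ll1/P$ and $T'|d|^2\ll Q|\zeta|^2$. Substitute $\x=\Sh_{-d}\mathbf y$, which preserves $\m_B$. By Taylor's formula the phase becomes $T'\lambda\Phi(\mathbf y)-\mathcal R(\mathbf y)$, where
\[
\mathcal R(\mathbf y)=T'\lambda\int_0^1t\,\nabla^2\Phi(\Sh_{-td}\mathbf y)[d,d]\,\dd t.
\]

By \eqref{flow}, the entries of $\nabla^2\Phi\circ\Sh_{-td}$ are functions of $p_i$, $\xi_i$ and $B^{-1/2}e^{-2L_i}$ with bounded derivatives. Since $Q\leqslant P\leqslant B^{1/2}$, every derivative of $\mathcal R$ of positive order in the variables $Qp_i$, $L_i$, $P\xi_i$ is $\mathrm{O}(|\zeta|^2)$. Hence
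\[
(1+|\zeta|)^7\hat\chi(\zeta)\,a_0(\Sh_{-d}\mathbf y)\,\e(-\mathcal R(\mathbf y))
\]
has bounded derivatives in these variables, uniformly in $\zeta$ and $\lambda$. Partition it over the $\mathrm{O}(Q^{16})$ cells of size $1/Q$ and apply Lemma \ref{rescale} to each. The dyadic piece contributes $\ll(T/T')^3\M(B/Q^4,T')$, as required.
\end{proof}

\section{The fourth moment}\label{s4}

We now run the induction and deduce the fourth moment estimate.

\begin{prop}\label{ind}
For $1\leqslant T\leqslant X$ and $1\leqslant B\leqslant X^2$,
\[
\M(B,T)\ll P^{30}\max(1,T^4B^{-8/3}).
\]
\end{prop}

\begin{proof}
We first round off the maximum. The function $\vartheta(s)=2s+\sqrt{4s^2+\delta^2}$ satisfies
\[
0\leqslant\vartheta(s)-\max(0,4s)\leqslant\delta,\qquad0\leqslant\vartheta'\leqslant4,\qquad0\leqslant\vartheta''\leqslant4/\delta.
\]
For $B=X^\beta$ and $T=X^\tau$, put
\[
\Psi(B,T)=X^{\vartheta(\tau-2\beta/3)+\delta(\beta+\tau)}.
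\]
The ratio of $\Psi(B,T)$ to $\max(1,T^4B^{-8/3})$ lies in $[1,P^4]$. The function $\Psi$ increases with $T$, and for $Q\geqslant1$,
\begin{equation}\label{psi}
\Psi(B/Q^4,T)\leqslant Q^{32/3}\Psi(B,T),\qquad\Psi(B/Q^{4/3},T/Q)\leqslant\Psi(B,T).
\end{equation}
By \eqref{triv},
\begin{equation}\label{base}
\M(B,T)+\N(B,T)\ll P^{24}\Psi(B,T)\qquad\text{if }\min(B,T)\leqslant P^6.
\end{equation}

Let $\kappa$ be the infimum of those $\kappa'\geqslant25\delta$ for which $\M(B,T)\ll X^{\kappa'}\Psi(B,T)$ holds throughout the stated range, for every bounded family. By \eqref{triv}, $\kappa$ is finite. It suffices to prove that $\kappa=25\delta$.

\textbf{The bound for $\N$.} Fix $0<q\leqslant\delta$ and let $Q=X^q$. For $B,T\geqslant P^6$, combine Lemma \ref{highlow}, Lemma \ref{free} with $\rho=Q^{-1/6}$, and \eqref{psi}. This gives
\[
\N(B,T)\lec\N(B/Q^{4/3},T/Q)+Q^{14}X^\kappa\Psi(B,T).
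\]
After at most $1/q$ iterations we reach the range of \eqref{base}, and by \eqref{psi} the value of $\Psi$ never increases along the way. As $q$ is arbitrarily small, we obtain throughout the range
\begin{equation}\label{Nbound}
\N(B,T)\lec X^\kappa\Psi(B,T).
\end{equation}

\textbf{The improved bound for $\M$.} Let $B,T\geqslant P^6$, and put $\alpha=\delta^3$, $\rho=X^{-\alpha}$ and $\rho_0=\rho^\delta$. Partition the amplitude over $\rho_0$-cells. Keep the cells with $|u|+|v|\leqslant C_0\rho_0$, for a large constant $C_0$, and subdivide the others into $\rho$-cells, which then satisfy $|u|+|v|\geqslant\rho_0$. Lemma \ref{forward} lets us discard the inadmissible cells of both sizes.

There remain $\mathrm{O}(\rho_0^{-4})$ cells of size $\rho_0$. By Lemma \ref{rescale} and \eqref{psi}, they contribute
\begin{equation}\label{near}
\ll\rho_0^{12}\M(\rho_0^4B,T)\lec\rho_0^{4/3}X^\kappa\Psi(B,T)\leqslant X^{\kappa-\delta^4}\Psi(B,T).
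\end{equation}

The remaining $\rho$-cells have $1\ll\G_\cc\ll\rho^{-4-2\delta}$ by Lemma \ref{geom}. Sort them into $\mathrm{O}(\log X)$ classes $\G_\cc\asymp\G$, and let $S$ be the sum of $\M_\cc(B,T)$ over one class. By Lemma \ref{geom}, the class has $\lec\rho^{-12}/\G$ members. So Lemma \ref{rescale} gives
\begin{equation}\label{S1}
S\lec\rho^4\G^{-1}X^\kappa\Psi(\rho^4B,T).
\end{equation}
Alternatively, apply Lemma \ref{forward} and \eqref{co1} to each cell and then sum. This gives $S\ll X^{4\epsilon}\rho^{-2}\G\,\N(B,\rho^2TX^{-\epsilon})+X^{-50}$, and so by \eqref{Nbound}
\begin{equation}\label{S2}
S\lec\rho^{-2}\G X^\kappa\Psi(B,\rho^2T).
\end{equation}

By Taylor's formula, in which the linear terms cancel,
\[
3\vartheta(s+8\alpha/3)+4\vartheta(s-2\alpha)\leqslant7\vartheta(s)+75\alpha^2/\delta\leqslant7\vartheta(s)+\delta\alpha.
\]
It follows that $\Psi(\rho^4B,T)^3\Psi(B,\rho^2T)^4\leqslant X^{-19\delta\alpha}\Psi(B,T)^7$. Multiplying the cube of \eqref{S1} by the fourth power of \eqref{S2}, we find
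\[
S^7\lec\rho^4\G X^{7\kappa-19\delta\alpha}\Psi(B,T)^7\ll X^{7\kappa-17\delta^4}\Psi(B,T)^7.
\]
Together with \eqref{near} and \eqref{base}, this shows that $\M(B,T)\lec(X^{\kappa-\delta^4}+P^{24})\Psi(B,T)$ in the whole range, for every bounded family. This is incompatible with $\kappa>25\delta$.
\end{proof}

For a smooth compactly supported $w$ on $\C^2\times\C\times(0,\infty)$ and $r\in\R$, define
\[
D_w(r)=\sum_{(p,L)\in\Lambda_B}\int w(p,L,\xi)\,\e\big(T\xi(F-r)\big)\,\dd\xi.
\]

\begin{theorem}[Fourth moment]\label{fourth}
Let $\mathcal W$ be a bounded family on $\C^2\times\C\times(0,\infty)$. For $X^{1/5}\leqslant T\leqslant X$ and $T^{3/2}\leqslant B\leqslant X^2$, uniformly in $\omega$,
\[
\E\int_\R\sup_{w\in\mathcal W}|D_w(r)|^4\,\dd r\lec B^3T^{-7/2}.
\]
\end{theorem}

\begin{proof}
Lemmata \ref{forward} and \ref{rescale} give $\M(B,T)\ll\rho^4\M(\rho^4B,T)+X^{-50}$ for $\rho\geqslant1/P$. At most $1/\delta$ applications bring $B$ down to $T^{3/2}$. Proposition \ref{ind} then yields $\M(B,T)\ll P^{30}T^{3/2}/B$.

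By \eqref{sep} and Minkowski's inequality, it suffices to treat a single $w$, uniformly over a bounded family. Let $\chi\in C_c^\infty(\R)$ have integral $1$. Then $D_w(r)=P\int S(\lambda,r)\,\dd\lambda$, where $\lambda\asymp1$ and
\[
S(\lambda,r)=\sum_{(p,L)\in\Lambda_B}\int\xi\,\chi(P(\xi-1))\,w(p,L,\lambda\xi)\,\e\big(T\lambda\xi(F-r)\big)\,\dd\xi.
\]
H\"older's inequality in $\lambda$ and Plancherel's theorem in $r$ give
\[
\E\int|D_w|^4\,\dd r\ll P^4\cdot T^{-1}\cdot P^{-3}B^4\cdot T^{-4}\M(B,T)\ll P^{31}B^3T^{-7/2}.
\]
Since $P=X^\delta$ with $\delta$ arbitrarily small, the theorem follows.
\end{proof}

\section{Oscillatory sums over closed geodesics}\label{s5}

In this section we specialize to $g_1=g_2$ and so pass to conjugacy classes. Write $X=e^y$. For $\gamma\neq1$, let $\gamma_0$ be the primitive element of which $\gamma$ is a positive power, and put
\[
Z(\gamma)=\{\zeta\in\C:\ y+2\zeta\equiv\ell(\gamma)+i\,\mathrm{hol}(\gamma)\pmod{2\pi i}\}.
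\]

\begin{prop}\label{geod}
Let $X^{1/5}\leqslant T\leqslant X^{4/7}$. Uniformly for $|\omega|=1$, $r\in\R$, and $w$ in a bounded family on $\C\times(0,\infty)$,
\[
\Sigma:=\sum_{[\gamma]\neq1}\ell(\gamma_0)\sum_{\zeta\in Z(\gamma)}\int w(\zeta,\xi)\,\e\big(T\xi(\Re(\omega\zeta)-r)\big)\,\dd\xi\lec X^{3/2}T^{3/8}.
\]
\end{prop}

\begin{proof}
Put $\rho=T^{-1/2}$, and denote the inner integral by $f(\zeta)$. Consider the element $b$ with eigenvalues $\mu=X^{1/2}e^\zeta$ and $\mu^{-1}$ on the eigenvectors $(1,q')^{\mathrm t}$ and $(-q'',1)^{\mathrm t}$. A direct computation gives $b=b(p,X^{1/2}e^L)$, where
\begin{equation}\label{eig}
p=\frac{1-\mu^{-2}}{1+q'q''\mu^{-2}}\,q,\qquad L=\zeta+\log\frac{1+q'q''\mu^{-2}}{1+q'q''}.
\end{equation}
Fix a non-negative $\chi\in C_c^\infty(\C^2)$ with $\chi(0)>0$. On such elements with $|\mu|>1$ put $k(b)=\chi(q/\rho)\sum_{n\in\Z}f(\zeta+\pi in)$, and put $k=0$ elsewhere.

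The centralizer $G_\gamma$ is conjugate to the diagonal subgroup, and $\Gamma\cap G_\gamma=\langle\gamma_0\rangle$ has covolume proportional to $\ell(\gamma_0)$ in it. The quotient $G_\gamma\backslash G$ is the space of ordered pairs of distinct lines in $\C^2$. Its invariant measure has a smooth positive density near $q=0$. Unfolding therefore gives
\begin{equation}\label{unfold}
\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}k(g^{-1}\gamma g)\,\dd g=c_\rho\Sigma,\qquad c_\rho\asymp\rho^4.
\end{equation}

By \eqref{eig}, the holomorphic map $(q/\rho,\zeta)\mapsto(p/\rho,L)$ is close to the identity on bounded sets, and $T(L-\zeta)$ is bounded there together with its derivatives. So the integrand in \eqref{unfold} equals $K_{w_1}(g,g;r)$ for some $w_1$ in a bounded family, where
\[
K_{w_1}(g_1,g_2;r)=\sum_{(p,L)\in\Lambda_{X^2}(g_1,g_2)}\int w_1(p/\rho,L,\xi)\,\e\big(T\xi(F-r)\big)\,\dd\xi.
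\]
By Lemma \ref{sym}(a), these sums have the same joint law as the sums $D_{w_1}(r)$ with $B=X^2/T^2$. Note that $B\geqslant T^{3/2}$.

Next we move $g_2$ away from $g_1$. Let $\mathcal U$ be the set of elements $h=\bar{\mathbf n}(\rho z_1)\mathbf n(\rho z_2)\mathbf a(e^l)$ with $|z_1|,|z_2|,|l|\leqslant1$. It has volume $\asymp T^{-2}$. Right multiplication by $h$ sends $(p,L)$ to $(\tilde p,\tilde L)$, where
\[
\tilde p'=p'+\frac{\rho z_1X^{-1}e^{-2L}}{1+\rho z_1p''},\quad\tilde p''=e^{-2l}\Big(\frac{p''}{1+\rho z_1p''}+\rho z_2\Big),\quad\tilde L=L+l+\log(1+\rho z_1p'').
\]
In the coordinates $(p/\rho,L)$, this map, its inverse and the function $T(\tilde L-L-l)$ are bounded on bounded sets, together with their derivatives. Hence, whenever $|\tilde r-r-\Re(\omega l)|\leqslant1/T$, we have
\[
K_{w_1}(g,g;r)=K_{w_2}(g,gh;\tilde r)
\]
for some $w_2$ in a fixed bounded family $\mathcal W$. The map $h\mapsto\Gamma gh$ has bounded multiplicity on $\mathcal U$. Averaging over $h$ and $\tilde r$ gives
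\[
|K_{w_1}(g,g;r)|^4\ll T^3\int_{\Gamma\backslash G}\int_\R\sup_{w_2\in\mathcal W}|K_{w_2}(g,g_2;\tilde r)|^4\,\dd\tilde r\,\dd g_2.
\]
Now integrate over $g$. By \eqref{unfold}, H\"older's inequality and Theorem \ref{fourth},
\[
\Sigma\lec T^2\big(T^3(X^2/T^2)^3T^{-7/2}\big)^{1/4}=X^{3/2}T^{3/8}.\qedhere
\]
\end{proof}

\section{The ambient prime geodesic theorem}\label{s6}

We first estimate a count with steep smooth cutoffs, and then remove the smoothing.

\subsection{The smoothed count}
For a compactly supported function $f$ on $[2,\infty)\times\R$, let
\[
\Pi(f)=\sum_{[\gamma]\text{ primitive}}\ \sum_{\theta\equiv\mathrm{hol}(\gamma)\ (2\pi)}f(\ell(\gamma),\theta)-\iint f(t,\theta)\,\dd\varpi_\Gamma(t)\,\frac{\dd\theta}{2\pi}.
\]
Fix a smooth even $\psi\geqslant0$ supported in $[-1,1]$, with integral $1$ and with $\psi\geqslant\frac12$ on $[-\frac12,\frac12]$. Put $\varphi_\eta(t,\theta)=\eta^{-2}\psi(t/\eta)\psi(\theta/\eta)$.

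Let $\Omega$ be a rectangle with sides parallel to the axes, contained in a disc of bounded radius about $(y,0)$, where $X=e^y$. We use the following consequence of the trace formula, which is \cite[Lemma 6.9]{DM} applied to boundedly many pieces of $\Omega$:
\begin{equation}\label{low}
\Pi(\mathbf 1_\Omega*\varphi_\eta)\ll X\eta^{-2}\log(2+1/\eta)\qquad(0<\eta\leqslant1).
\end{equation}

\begin{prop}\label{smooth}
For $\Omega$ as above and $X^{-1/2}\leqslant\eta\leqslant X^{-1/4}$,
\[
\Pi(\mathbf 1_\Omega*\varphi_\eta)\lec X^{3/2}\eta^{-3/8}.
\]
\end{prop}

\begin{proof}
Put $f=\mathbf 1_\Omega*\varphi_\eta$ and $\eta_1=X^{-1/4}$. Let $\chi_0$ be a smooth radial cutoff, equal to $1$ near $0$ and supported where $|\hat\varphi_1|\geqslant\frac12$. Decompose $f=f_0+\sum_Tf_T$, where $\hat f_0(k)=\hat f(k)\chi_0(\eta_1k)$ and the $\hat f_T$ are smooth radial dyadic pieces of $\hat f$ with $|k|\asymp T\gg X^{1/4}$. Let $w_0$ be a smooth cutoff at unit scale, equal to $1$ within distance $1$ of $\Omega$. Then
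\[
\Pi(f)=\Pi(w_0f_0)+\sum_T\Pi(w_0f_T).
\]

We have $f_0=\mathbf 1_\Omega*\varphi_{\eta_1}*\Theta$, where $\hat\Theta(k)=\chi_0(\eta_1k)\hat\varphi_1(\eta k)/\hat\varphi_1(\eta_1k)$. The function $\Theta$ has bounded $L^1$-norm, and its mass outside the disc of radius $\frac12$ is negligible. Applying \eqref{low} to translates of $\Omega$ gives $\Pi(w_0f_0)\lec X^{3/2}$.

The terms with $2T>X^{4/7}$ are negligible in total, by the decay of $\hat\varphi_1(\eta k)$. For the other $T$, the integral in $\Pi(w_0f_T)$ is negligible, because $w_0\,\dd\varpi_\Gamma$ has a smooth density with all derivatives $\mathrm{O}(X^2)$. We extend the sum to all classes, with weights $\ell(\gamma_0)/\ell(\gamma)$. This costs $\mathrm{O}(X)$, since $f_T\ll1$ and, by \eqref{DM}, only $\mathrm{O}(X)$ imprimitive classes occur.

Now write $f_T$ as a Fourier integral in the polar coordinates $k=T\xi(\cos\phi,\sin\phi)$, with $\xi\asymp1$. The transform of an interval can be written either as an integral over the interval or as a difference of two endpoint terms. So, for fixed $\phi$, the function $\hat{\mathbf 1}_\Omega(k)$ is a superposition of linear phases in $\xi$, multiplied by $1$, $\xi^{-1}$ or $\xi^{-2}$, of total mass
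\[
\ll(1+T|\cos\phi|)^{-1}(1+T|\sin\phi|)^{-1}.
\]
To each phase we apply Proposition \ref{geod}, with $\omega=e^{-i\phi}$ and with $2T$ in place of $T$. The factors $w_0$, $1/\ell$ and $(1+\eta T)\hat\varphi_1(\eta k)$ are absorbed into the amplitude. Since
\[
\int_0^{2\pi}\frac{T^2\,\dd\phi}{(1+T|\cos\phi|)(1+T|\sin\phi|)}\ll\log T,
\]
we obtain $\Pi(w_0f_T)\lec X^{3/2}T^{3/8}(1+\eta T)^{-1}+X$. Summing over dyadic $T$ completes the proof.
\end{proof}

\subsection{Passage to sharp cutoffs}

\begin{proof}[Proof of Theorem \ref{main}]
By cutting $I$ into intervals of length at most $1$ and summing a geometric series, we may assume that $I\subseteq[y-1,y]$ with $y$ large. Put $X=e^y$ and $h=|I|+|J|$, so that $h\ll1$. If $h\leqslant X^{-1/13}$, then $h^{2/3}X^{5/3}\leqslant h^{3/11}X^{18/11}$, and the claim follows from \eqref{DM}. Otherwise put
\[
\eta=(X^{1/2}h)^{-8/11},\qquad\text{so that}\qquad X^{-4/11}\ll\eta\leqslant X^{-4/13}\leqslant h.
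\]

Lift $I\times J$ to a rectangle $\Omega$ in the plane. Let $\Omega^+$ and $\Omega^-$ be obtained by moving its sides outwards and inwards by $2\eta$; the second may be empty. Then
\[
\mathbf 1_{\Omega^-}*\varphi_\eta\leqslant\mathbf 1_\Omega\leqslant\mathbf 1_{\Omega^+}*\varphi_\eta.
\]
The integrals of the outer two functions against $\dd\varpi_\Gamma\,\dd\theta$ differ by $\mathrm{O}(X^2h\eta)$. By Proposition \ref{smooth},
\[
E_\Gamma(I,J)\lec X^2h\eta+X^{3/2}\eta^{-3/8}=2h^{3/11}X^{18/11}.\qedhere
\]
\end{proof}

\begin{remark}\label{lower}
No exponent below $3/2$ can hold for all $\Gamma$, $I$ and $J$. Take an order in a quaternion division algebra over $\mathbb Q(i)$, and let $\Gamma$ be a torsion-free subgroup of finite index in the image of its norm one group. This lattice is uniform, and its traces are Gaussian integers. The imaginary part of a trace is $\pm2\sinh(\ell/2)\sin(\theta/2)$, whose absolute value lies strictly between $0$ and $1$ if $0<\ell\leqslant x$ and $0<\theta<e^{-x/2}$. So for $I=[x-1,x]$ and $J=(0,e^{-x/2})$ we have $\pi_\Gamma(I,J)=0$ and $|E_\Gamma(I,J)|\gg e^{3x/2}/x$. The optimal uniform exponent therefore lies in $[3/2,18/11]$, and determining it remains open.
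\end{remark}

\begin{thebibliography}{99}
\bibitem{Av} M. Avdispahi\'c, \emph{On the prime geodesic theorem for hyperbolic 3-manifolds}, arXiv:1705.05626.
\bibitem{BCCFL} O. Balkanova, D. Chatzakos, G. Cherubini, D. Frolenkov and N. Laaksonen, \emph{Prime geodesic theorem in the 3-dimensional hyperbolic space}, Trans. Amer. Math. Soc. \textbf{372} (2019); arXiv:1712.00880.
\bibitem{BBCL} A. Balog, A. Bir\'o, G. Cherubini and N. Laaksonen, \emph{Bykovskii-type theorem for the Picard manifold}, Int. Math. Res. Not. (2022); arXiv:1911.01800.
\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011).
\bibitem{DM} L. Dever and D. Mili\'cevi\'c, \emph{Ambient prime geodesic theorems on hyperbolic 3-manifolds}, Int. Math. Res. Not. (2023); arXiv:2004.11774.
\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019).
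\bibitem{Ka} I. Kaneko, \emph{The prime geodesic theorem for Bianchi orbifolds}, arXiv:2403.06626.
\bibitem{LQ} C. Li and Z. Qi, \emph{Mean Lindel\"of hypothesis and prime geodesic theorem on Bianchi manifolds}, arXiv:2609.16181.
\bibitem{MMO} G. Margulis, A. Mohammadi and H. Oh, \emph{Closed geodesics and holonomies for Kleinian manifolds}, Geom. Funct. Anal. \textbf{24} (2014).
\bibitem{RS} O. Robert and P. Sargos, \emph{Three-dimensional exponential sums with monomials}, J. Reine Angew. Math. \textbf{591} (2006).
\bibitem{Sa} P. Sarnak, \emph{The arithmetic and geometry of some hyperbolic three manifolds}, Acta Math. \textbf{151} (1983).
\bibitem{SW} P. Sarnak and M. Wakayama, \emph{Equidistribution of holonomy about closed geodesics}, Duke Math. J. \textbf{100} (1999).
\end{thebibliography}

\end{document}
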